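\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}
\newcommand{\x}{\mathbf x}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hgt}{\operatorname{ht}}
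\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Quadric surfaces with three prime coordinates]{Quadric surfaces with three arbitrary weights and three prime coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral quadratic form in four variables, not necessarily diagonal, with non-square determinant and non-zero principal minors. We count the zeros of $F$ with arbitrary weights on two variables, saving a power in the error term, and with arbitrary bounded weights on three variables. In the absence of local obstructions, we show that $F(p_1,p_2,p_3,y)=0$ has $\gg X^2(\log X)^{-C}$ solutions up to $X$ with $p_1,p_2,p_3$ prime and $y$ almost prime. The main input is a bilinear estimate for automorphic functions on expanding horospheres.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about a variety with many integer points is how freely their coordinates can be prescribed, and in particular whether they can be prime. For non-diagonal quadratic equations, prime solutions were counted by Zhao \cite{Zh} in nine variables and, for generic forms, by Green \cite{Gr} in eight and by Pei \cite{Pei} in seven. In four variables the circle method needs Heath-Brown's refinement \cite{HB} even to count unrestricted zeros, and work on primes has centred on sums of squares. Greaves \cite{Gre} and Plaksin \cite{Pl} treated Lagrange's equation with two prime variables. Very recently Sun \cite{Sun} made the other two variables almost prime, and Green and Peluse \cite{GP} made all four prime. These arguments rely on the form being a sum of two binary forms.

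For a general quaternary form, Guria, Sharma and Singh \cite{GSS} obtained an asymptotic formula with an arbitrary weight on \emph{one} variable, and deduced the existence of zeros with one prime coordinate. They suggest that further weights can be accommodated by increasing the number of variables. We show that a quadric surface can already carry \emph{three} arbitrary weights, and that three of its coordinates can be made prime.

\medskip
Let $F(\x)=\x^TM\x$ with $M\in M_4(\Z)$ symmetric. We assume throughout that
\begin{equation}\label{hyp}
\Delta=\det M\ \text{ is not a square, and no principal minor of $M$ vanishes.}
\end{equation}
Fix a smooth function $w$ with compact support in $(0,\infty)^4$. A \emph{sequence} is a finitely supported complex function on the positive integers. We write
\[
\hat A(\theta)=\sum_nA(n)e(-n\theta),\qquad \|A\|_2^2=\sum_n|A(n)|^2,\qquad \cD(A)=\sup_{I}\Big|\sum_{n\in I}A(n)\Big|,
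\]
where $I$ runs over all finite arithmetic progressions. Let $\mathcal F_R$ be the set of elements of $\Q/\Z$ with denominator at most $R$. The local data of the problem are the numbers
\begin{equation}\label{sigma}
\sigma(\kappa,\beta)=\lim_{X\to\infty}\frac1{X^2}\sum_{\substack{\x\in\Z^4\\F(\x)=0}}w\Big(\frac\x X\Big)e\Big(\kappa_1x_1+\kappa_2x_2+\frac{\beta_1x_1+\beta_2x_2}X\Big)
\end{equation}
for $\kappa\in(\Q/\Z)^2$ and $\beta\in\R^2$. In Section \ref{secbalance} we express them through Gauss sums and oscillatory integrals. See \cite{Li,HSS} for their relation to local densities and the Brauer--Manin obstruction.

\begin{theorem}\label{two}
There is an absolute constant $\delta>0$ such that, for all sequences $A,B$ and all $1\le R\le X^{1/100}$,
\begin{align*}
\sum_{\substack{\x\in\Z^4\\F(\x)=0}}A(x_1)B(x_2)w\Big(\frac\x X\Big)
&=\sum_{\kappa\in\mathcal F_R^2}\int_{[-R,R]^2}\sigma(\kappa,\beta)\hat A\Big(\kappa_1+\frac{\beta_1}X\Big)\hat B\Big(\kappa_2+\frac{\beta_2}X\Big)d\beta\\
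&\qquad+O_\ve\big(X^{1+\ve}R^{-\delta}\|A\|_2\|B\|_2\big).
\end{align*}
\end{theorem}

The trivial bound for the sum is $X^{1+\ve}\|A\|_2\|B\|_2$, so a power of $X$ is saved with no hypothesis on either sequence. For bounded sequences we can add a third weight.

\begin{theorem}\label{three}
For every $\ve>0$ there is $\eta>0$ with the following property. If $X\ge1/\eta$, and $A_1,A_2,A_3$ are sequences bounded by $1$ with $\min_i\cD(A_i)\le\eta X$, then
\[
\Big|\sum_{\substack{\x\in\Z^4\\F(\x)=0}}A_1(x_1)A_2(x_2)A_3(x_3)w\Big(\frac\x X\Big)\Big|\le\ve X^2.
\]
\end{theorem}

By multilinearity, the sum with three arbitrary bounded weights is therefore determined up to $o(X^2)$ by their distribution in arithmetic progressions.

\subsection{Applications}

\subsubsection{\textbf{Prime solutions}} Our principal application is a local--global principle.

\begin{theorem}\label{primes}
Suppose that $F=0$ has a solution in $(0,\infty)^4$ and, for every prime $p$, a solution in $(\Z_p^\times)^3\times\Z_p$. Then there is $r=r(F)$ such that, for all large $X$, the equation
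\[
F(p_1,p_2,p_3,y)=0
\]
has $\gg X^2(\log X)^{-C}$ solutions in $[1,X]^4$ in which $p_1,p_2,p_3$ are primes and $y$ has at most $r$ prime factors. Here $C$ is absolute. The solutions of this kind are Zariski dense in the cone $F=0$.
\end{theorem}

If the local solutions can be chosen in $(\Z_p^\times)^4$, then $r$ is absolute too. The theorem applies, for instance, to
\[
p_1^2+p_2^2+p_3^2+p_1p_2+p_2p_3+p_3p_1=6y^2 .
\]
More generally, let $Q$ be a ternary form with non-zero principal minors such that $-\det Q$ is not a square. Subject to the local conditions above, $Q$ takes square values on a Zariski dense set of prime triples.

\subsubsection{\textbf{The M\"obius function}} The prime number theorem in progressions and Theorem \ref{three} give the following.

\begin{corollary}
Uniformly in sequences $A,B$ bounded by $1$,
\[
\sum_{F(\x)=0}\mu(x_1)A(x_2)B(x_3)w(\x/X)=o(X^2).
\]
\end{corollary}

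\subsubsection{\textbf{Sparse sequences}} If $A,B$ are supported in $[1,X]$, the main term of Theorem \ref{two} is $O(R^8X^{1/2}\cD(A)\|B\|_2)$ by partial summation. The choice $R=X^{\rho/50}$ gives the next statement.

\begin{corollary}
Let $A,B$ be supported in $[1,X]$, and suppose $\cD(A)\le X^{1/2-\rho}\|A\|_2$ with $0<\rho\le\frac12$. Then
\[
\sum_{F(\x)=0}A(x_1)B(x_2)w(\x/X)\ll_\rho X^{1-\delta\rho}\|A\|_2\|B\|_2
\]
for an absolute constant $\delta>0$.
\end{corollary}

Since only $\ell^2$ norms appear, this allows two coordinates to be restricted to well distributed sets whose density is a small negative power of $X$.

\medskip\noindent\textbf{Remarks.}
\begin{enumerate}
\item We do not make the fourth coordinate prime, and Theorem \ref{primes} is a lower bound, not an asymptotic formula. Section \ref{secoutline} explains both limitations.
\item The results of \cite{GSS} allow a single weight with very thin support, such as a short interval. They are not contained in ours.
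\item If $\Delta$ is a square and $F$ is isotropic, the surface is ruled by rational lines. Prime points can then be sought on those lines by \cite{GT}. Under \eqref{hyp} there are no rational lines.
\end{enumerate}

\subsection*{Notations} The letters $C$ and $c,\delta$ denote large and small positive absolute constants, not necessarily the same at each occurrence. Implied constants may depend on $F$, $w$ and $\ve$, and $X$ is large. We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$, $\Nm$ for the norm to $\Q$, and $\E$ for an average. We may assume that $F$ is isotropic over $\Q$. Otherwise Theorems \ref{two} and \ref{three} are trivial, and the hypothesis of Theorem \ref{primes} fails by Hasse--Minkowski.

\section{Outline of the proof}\label{secoutline}

\subsection{Two weights} The zeros of $F$ are parametrised by four binary Hermitian forms $x_i=H_i(v)$ over $K=\Q(\sqrt\Delta)$. The sum in Theorem \ref{two} is thus essentially
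\[
\int_{\T^2}\vartheta(\theta)\hat A(\theta_1)\hat B(\theta_2)\,d\theta,\qquad \vartheta(\theta)=\sum_{|v|\asymp\sqrt X}e\big(\theta_1H_1(v)+\theta_2H_2(v)\big).
\]
Typically $|\vartheta|\approx X$, so even square-root cancellation in $\vartheta$ only recovers the trivial bound. We need cancellation in the integral itself.

Now $\vartheta/X$ is an automorphic function restricted to an expanding horosphere. Moving $\theta_1$ or $\theta_2$ by multiples of $1/X$ runs two commuting unipotent flows. These flows are mixing, so on most small rectangles $\vartheta$ is almost orthogonal to \emph{every} product of a function of $\theta_1$ and a function of $\theta_2$. Near the cusps, where $\vartheta$ is large, we count solutions of a quadratic congruence instead.

The use of homogeneous dynamics for theta sums follows Marklof \cite{Ma}, and bounds for theta series by lattice point counts appear in \cite{BGHM}. Our combination of Cauchy--Schwarz with mixing is in the spirit of Venkatesh \cite{Ve}.

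\subsection{The third weight} There is a torus of transformations $\gamma$ fixing $H_2$ and $H_3$. If $v$ has many split prime factors, then many of the points $\gamma v$ are integral. We average over these and remove the weights on $x_2,x_3$ by Cauchy--Schwarz. This leaves
\[
\sum_vA_1(H_1(\gamma v))\overline{A_1(H_1(\gamma'v))},
\]
which is a sum with two weights.

This amplification is the one used for sums of squares by Green and Peluse \cite{GP}; see also \cite{Sun}. In their setting the resulting sum is a linear pattern, controlled by a Gowers norm. Here it lives on a new quadric surface with large coefficients, so we need the two-weight estimate with polynomial uniformity.

To beat the sparsity of the primes we must restrict to $v$ with unusually many prime factors, and this loses the asymptotic formula. An arbitrary weight on $x_4$ would lead back to a sum with four weights. A sieve weight on $x_4$ only introduces congruence conditions.

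\section{Preliminaries}

\subsection{Hermitian forms} A \emph{Hermitian form} is a function $H(v)=v^*hv$ on $K^2$, where $h$ lies in the four-dimensional $\Q$-space $\mathrm{Herm}$ of Hermitian $2\times2$ matrices over $K$. Call a pair $(H,H')$ \emph{regular} if $\det h\det h'\ne0$ and the binary form $\det(b_1h+b_2h')$ is non-singular.

Identify $K^2$ with $\Q^4$ once and for all. The \emph{height} of a rational vector or form is the largest absolute value of a numerator or denominator of its coefficients. A \emph{system of height $P\ge2$} consists of the following data:
\begin{itemize}
\item a coset $\cC$ of a lattice $\cL\subset K^2$, with a base point and a basis of height at most $P$;
\item a regular pair $(H,H')$ of height at most $P$, taking integer values on $\cC$;
\item a smooth function $W$ on $\R^4$, supported in $|v|\le P$, whose derivatives of order $j\ge0$ are $O_j(P^j)$.
\end{itemize}
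Quantities of height $O(P^C)$ are called \emph{controlled}. Note that $H$ modulo $q$ has period $2q\cL$ on $\cC$. Put
\[
\mathcal S(A,B)=\sum_{v\in\cC}W(v/\sqrt X)A(H(v))B(H'(v)).
\]

\begin{lemma}\label{count}
\textup{(i)} The form $H$ takes any given value at $O(P^CX\log X)$ points $v\in\cC$ with $|v|\le P\sqrt X$. Hence $\mathcal S(A,B)\ll P^CX\log X\,\|A\|_2\|B\|_2$ for all $A,B\in\ell^2(\Z)$.

\textup{(ii)} Let $|f|\le1$ have period $q\cL$, and let $W_1$ be supported in $|v|\le P$ with $|W_1|+|\nabla W_1|\le U$. Then
\[
\sum_{v\in\cC}f(v)W_1(v/\sqrt X)=\frac{X^2}{\operatorname{covol}\cL}\,\E_{\cC}f\int W_1+O(P^CqUX^{3/2}).
\]
\end{lemma}

\begin{proof}
For (i), diagonalise $H$ over $\Q$, and use H\"older's inequality with the bound $\int_0^1|\sum_{|y|\le Y}e(\alpha y^2)|^4d\alpha\ll Y^2\log Y$. The bound for $\mathcal S$ follows by Cauchy--Schwarz. Part (ii) is trivial for $q>\sqrt X$. Otherwise it follows on tiling $\R^4$ by fundamental domains of $q\cL$.
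\end{proof}

\subsection{Parametrising the quadric} Splitting off a hyperbolic plane shows that $F$ is similar to the determinant on $\mathrm{Herm}$. So there is an isomorphism $\iota:\mathrm{Herm}\to\Q^4$ with $F\circ\iota$ proportional to $\det$, and we are free to rescale it. Write
\[
\x(v)=\iota(vv^*)=(H_1(v),\dots,H_4(v)),\qquad H_i(v)=v^*h_iv .
\]
The determinant is self-dual, up to a scalar, under the trace pairing. Hence $\det(\sum b_ih_i)$ is proportional to $b^TM^{-1}b$. By \eqref{hyp} and Jacobi's identity for complementary minors,
\begin{equation}\label{nondeg}
\det\text{ is non-degenerate on the span of any non-empty subset of }h_1,\dots,h_4 .
\end{equation}
In particular every pair $(H_i,H_j)$ with $i\ne j$ is regular.

Let $\chi$ be the quadratic character of $K$, and let $\fa$ run over fixed representatives of the ideal classes. Choose a function $\varrho$ on $\R^4$, smooth where $vv^*\ne0$ and homogeneous of degree zero, with $\sum_{\epsilon\in\cO_K^\times}\varrho(\epsilon v)=1$. For imaginary $K$ take a constant. For real $K$ take a compactly supported function of $\log(|v'|/|v''|)$, where $v',v''$ are the two real images of $v$.

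\begin{lemma}\label{param}
Scale $\iota$ so that $\iota^{-1}(\Z^4)\subset M_2(\cO_K)$. Let $f$ be finitely supported on $\Z^4\setminus\{0\}$, and extend it by zero to $\Q^4$. Then
\[
\sum_{F(\x)=0}f(\x)=\sum_{n\ne0}\mu(|n|)\chi(|n|)\sum_{\fa}\ \sum_{0\ne v\in\fa\oplus\fa}\varrho(v)f\Big(\frac{n\,\x(v)}{\Nm\fa}\Big).
\]
\end{lemma}

\begin{proof}
Let $\lambda\subset K^2$ be a $K$-line and $0\ne v\in\lambda$, and let $\mathfrak c$ be the ideal generated by the coordinates of $v$. The entries of $vv^*$ generate $\mathfrak c\bar{\mathfrak c}$, so $Z_\lambda=vv^*/\Nm\mathfrak c$ is integral and primitive. Up to sign it depends only on $\lambda$. The non-zero singular integral Hermitian matrices are the $gZ_\lambda$ with $g\in\Z\setminus\{0\}$.

The pairs $(\fa,v)$ with $0\ne v\in\lambda\cap(\fa\oplus\fa)$, taken modulo units, correspond bijectively to the integral ideals $\mathfrak b=\mathfrak c\fa^{-1}$. Moreover $vv^*/\Nm\fa=\pm\Nm\mathfrak b\,Z_\lambda$. So $gZ_\lambda$ is counted with weight $\sum_{m\Nm\mathfrak b=|g|}\mu(m)\chi(m)$. This equals $1$ because $\zeta_K(s)/L(s,\chi)=\zeta(s)$.
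\end{proof}

When $f$ contains the factor $w(\x/X)$, the term with index $n$ is a sum over $O(1)$ cosets of fixed lattices. It carries one of finitely many smooth compactly supported weights, at scale $\sqrt{X/|n|}$, and it vanishes unless $n\ll X$.

\subsection{Mixing} Let $k$ be a quadratic field or $\Q\times\Q$, with maximal order $\cO_k$ and discriminant $d_k$. Then $k_\infty=k\otimes\R$ is $\mathbb C$ or $\R^2$. Let $\mathbf G=SL_2(k_\infty)$, let $\Gamma\subset SL_2(\cO_k)$ be the principal congruence subgroup of level $N$, and let $m$ be the invariant probability measure on $\Gamma\backslash\mathbf G$. The volume formulae of Humbert and Siegel (see \cite{Bo}) give $\operatorname{vol}(\Gamma\backslash\mathbf G)\ll(N|d_k|)^C$ for a fixed Haar measure. Derivatives and $C^r$ norms refer to right translation, and
\[
n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.
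\]

\begin{lemma}\label{mixing}
There is an absolute constant $r\ge1$ such that, if $g\in\mathbf G$ has norm at least $U\ge1$ in each simple factor of $\mathbf G$, then
\[
\int\phi_1(xg)\phi_2(x)\,dm(x)=\int\phi_1\,dm\int\phi_2\,dm+O\big(U^{-\delta}\|\phi_1\|_{C^r}\|\phi_2\|_{C^r}\big).
\]
The implied constant is independent of $k$ and $N$.
\end{lemma}

This is the uniform spectral gap of Selberg \cite{Se} and Gelbart--Jacquet \cite{GJ} (see also \cite{BB}), combined with the decay of matrix coefficients \cite{CHH}. Compare \cite[Section 9]{Ve}.

\subsection{The sieve} We use the fundamental lemma \cite[Lemma 6.3]{IK} in the following form.

\begin{lemma}\label{fl}
Let $\varkappa\ge2$, $y\ge z\ge2$ and $s=\log y/\log z$, and let $\Pi$ be a product of distinct primes below $z$. There are weights $|\lambda_d^\pm|\le1$, supported on $d\mid\Pi$ with $d\le y$, such that
\[
\sum_{d\mid n}\lambda_d^-\le1_{(n,\Pi)=1}\le\sum_{d\mid n}\lambda_d^+,\qquad
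\sum_d\lambda_d^\pm g(d)=\big(1+O_\varkappa(e^{-s})\big)\prod_{p\mid\Pi}(1-g(p))
\]
for every multiplicative $g$ with $0\le g(p)\le\min(1-1/\varkappa,\varkappa/p)$.
\end{lemma}

\section{Initial reduction: passing to a horosphere}\label{secred}

Fix a system of height $P$. Then $\mathcal S(A,B)=\int_{\T^2}\vartheta(\theta)\hat A(\theta_1)\hat B(\theta_2)\,d\theta$, where
\[
\vartheta(\theta)=\sum_{v\in\cC}W(v/\sqrt X)\,e\big(\theta_1H(v)+\theta_2H'(v)\big).
\]
For $R\le X^{1/100}$ let $\fM\subset\T$ be the union of the disjoint arcs $|\theta-\kappa|\le R/X$ with $\kappa\in\mathcal F_R$. Its measure is at most $2R^3/X$. Our key estimate is the following.

\begin{proposition}\label{minor}
For all sequences $A,B$ and all $1\le R\le X^{1/100}$,
\[
E:=\int_{\T^2\setminus\fM^2}\vartheta(\theta)\hat A(\theta_1)\hat B(\theta_2)\,d\theta\ll P^CX^{1+\ve}R^{-\delta}\|A\|_2\|B\|_2 .
\]
\end{proposition}

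The proof is completed in Section \ref{secbalance}. Until then we assume, as we may, that $P\le X$ and $\|A\|_2=\|B\|_2=1$.

\subsection{The algebra of a regular pair}\label{algebra} The matrix $\Xi=h^{-1}h'$ satisfies
\[
\det(b_1+b_2\Xi)=\det(b_1h+b_2h')/\det h .
\]
So its characteristic polynomial is rational, with distinct non-zero roots. Thus $k=\Q[\Xi]$ is a quadratic field or $\Q\times\Q$, and $K^2$ is free of rank one over $L=K[\Xi]=k\oplus k\sqrt\Delta$. Let $v_0$ be a controlled generator, small enough that $\cC\subset(\cO_k\oplus\cO_k\sqrt\Delta)v_0$.

Let $l\mapsto\bar l$ be the conjugation of $L/k$. Since $\Xi^*h=h\Xi$, we have $l^*h=h\bar l$. Therefore $H(lv_0)=v_0^*h\,l\bar l\,v_0$ is a $\Q$-linear function of $l\bar l\in k$, and so is $H'(lv_0)$. With $\Tr=\Tr_{k/\Q}$ this gives
\begin{equation}\label{trace}
H(lv_0)=\Tr(\xi_1l\bar l),\qquad H'(lv_0)=\Tr(\xi_2l\bar l),\qquad\xi_2=\Xi\xi_1 .
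\end{equation}
The elements $\xi_1,\xi_2$ form a controlled basis of $k$. They are invertible because $H,H'$ are non-singular. Hence their images under both homomorphisms $k\to\mathbb C$ have size between $P^{-C}$ and $P^C$, up to constants. For $\theta\in\R^2$ put
\[
\theta\cdot\xi=\theta_1\xi_1+\theta_2\xi_2\in k_\infty,\qquad g_\theta=n(\theta\cdot\xi)\,a(X^{-1/2}).
\]

\subsection{The theta function} Define
\[
\hgt(g)=\sum_{\lambda\in\cO_k^2}e^{-|\lambda g|^2},
\]
where $\lambda$ runs over row vectors. This is left invariant under $SL_2(\cO_k)$, and right invariant under the standard maximal compact subgroup. For any lattice in $\R^4$, a ball of radius $\rho\ge1$ contains $O(\rho^4)$ times as many lattice points as the unit ball about $0$. Hence
\begin{equation}\label{ht}
\hgt(g)\asymp\#\{\lambda:|\lambda g|\le1\}\asymp\sum_\lambda(1+|\lambda g|)^{-5},
\end{equation}
and every derivative of $\hgt$ is $O(\hgt)$.

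\begin{lemma}\label{theta}
There are a principal congruence subgroup $\Gamma$ of controlled level and a smooth function $\Theta$ on $\Gamma\backslash\mathbf G$ such that $\vartheta(\theta)=X\Theta(g_\theta)$. The function $\Theta$ and its derivatives of order at most $r$ are $O(P^C\hgt)$.
\end{lemma}

\begin{proof}
For $y\in k_\infty^2$ write $v(y)=(y_1+y_2\sqrt\Delta)v_0$ and $\mathfrak q(y)=y_1^2-\Delta y_2^2$. Put $W_1(y)=W(v(y))$. Let $\varphi$ be the indicator function of $\{y\in\cO_k^2:v(y)\in\cC\}$. It has a controlled period $N_0$.

Let $\omega$ be the Weil representation of $SL_2$ over the adeles of $k$ attached to the binary form $\mathfrak q$, see \cite{We}. At infinity, for $t$ in the identity component of $k_\infty^\times$,
\[
\omega(n(z)a(t))f(y)=|\Nm t|\,e\big(\Tr z\mathfrak q(y)\big)f(ty).
\]
Define $\Theta(g)=\sum_y\varphi(y)(\omega(g)W_1)(y)$. Then $\vartheta(\theta)=X\Theta(g_\theta)$ by \eqref{trace}.

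Regard $\varphi$ as a function on the finite adeles. It is fixed by $n(z)$ for integral $z$. Its Fourier transform is supported in $(2\Delta N_0d_k)^{-1}\hat\cO_k^2$. So $\varphi$ is also fixed by the lower unipotent matrices with entry divisible by $N=(2\Delta N_0d_k)^2$. At each finite place these two groups generate a group containing the principal congruence subgroup of level $N$. Summation over $k^2$ is $SL_2(k)$-invariant \cite{We}, so $\Theta$ is invariant under the group $\Gamma$ of level $N$.

Write $g=n(z)a(t)u$ with $u$ in the maximal compact subgroup. A derivative of $\Theta$ at $g$ equals
\[
|\Nm t|\sum_y\varphi(y)f(ty)e\big(\Tr z\mathfrak q(y)\big),
\]
where each fixed Schwartz seminorm of $f$ is $O(P^C)$. Here we use that the archimedean representation depends only on $\Delta$ and the type of $k_\infty$.

Restrict $y$ to one class modulo $N_0$ and square the absolute value. Write the two variables as $y+d$ and $y$, and apply Poisson summation in $y$. With $c_1=2$ and $c_2=-2\Delta$, the square is
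\[
\ll P^C\prod_{i=1,2}\ \sum_{d_i\in\cO_k}\ \sum_{j_i\in(N_0d_k)^{-1}\cO_k}\big(1+|td_i|+|t^{-1}(c_id_iz+j_i)|\big)^{-5}.
\]
On putting $\lambda=N_0d_k(c_id_i,j_i)$ in \eqref{ht}, we see that each factor is $O(P^C\hgt(g))$.
\end{proof}

\subsection{Separating the cusp} Choose a controlled integer $N_1\ge1$ with $N_1\xi_1,N_1\xi_2\in N\cO_k$. Then $\Gamma g_\theta$ is well defined for $\theta\in(\R/N_1\Z)^2$. In this and the next section, $\int\cdots d\theta$ denotes the mean value over this torus. This changes nothing for functions of period $1$.

Fix a smooth function $0\le\psi_0\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a parameter $T\ge1$ put $\Theta^\flat=\Theta\cdot\psi_0(\hgt/T)$. By Lemma \ref{theta},
\begin{equation}\label{flat}
\|\Theta^\flat\|_{C^r}\ll P^CT .
\end{equation}
We write $E=E_{\rm bulk}+E_{\rm cusp}$, where the two terms are the contributions of $\Theta^\flat$ and $\Theta-\Theta^\flat$.

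\section{Analysis of \texorpdfstring{$E_{\rm bulk}$}{the bulk}}

We first record the equidistribution of the horosphere with polynomial dependence on $P$. The proof is Margulis's thickening argument, as in \cite{KM}.

\begin{lemma}\label{equi}
For smooth $\Psi$ on $\Gamma\backslash\mathbf G$,
\[
\int\Psi(g_\theta)\,d\theta=\int\Psi\,dm+O\big(P^CX^{-\delta}\|\Psi\|_{C^r}\big).
\]
\end{lemma}

\begin{proof}
Define $f$ on $\mathbf G$ by $f(n(\theta\cdot\xi)b)=f_1(\theta)f_2(b)$ for lower triangular $b$. Here $f_1\ge0$ is a bump function whose translates by $N_1\Z^2$ have constant sum, and $f_2\ge0$ is a bump function supported within $\epsilon$ of the identity. Normalise so that $\int f=1$.

The matrices in the support of $f$ have size $O(P^C)$. So $\tilde f(x)=\sum_{\gamma\in\Gamma}f(\gamma x)$ has $O(P^C)$ non-zero terms at any point, and $\|\tilde f\|_{C^r}\ll(P/\epsilon)^C$.

Put $a=a(X^{-1/2})$. The element $a^{-1}ba$ is again within $O(\epsilon)$ of the identity, and Haar measure is a product measure in the coordinates $(\theta,b)$. Hence
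\[
\int\Psi(g_\theta)\,d\theta+O(\epsilon\|\Psi\|_{C^1})=\int_{\mathbf G}f(g)\Psi(ga)\,dg=\operatorname{vol}(\Gamma\backslash\mathbf G)\int\tilde f(x)\Psi(xa)\,dm(x).
\]
Apply Lemma \ref{mixing}, and take $\epsilon$ to be a small negative power of $X$.
\end{proof}

\begin{proposition}\label{bilinear}
If $\int\phi\,dm=0$, then for all $\alpha_1,\alpha_2\in L^2(\R/N_1\Z)$,
\[
\int\phi(g_\theta)\alpha_1(\theta_1)\alpha_2(\theta_2)\,d\theta\ll P^CX^{-\delta}\|\phi\|_{C^r}\|\alpha_1\|_2\|\alpha_2\|_2 .
\]
\end{proposition}

\begin{proof}
Normalise the three norms to be $1$. Let $s,s'$ range over $[0,U_1]$, and $u,u'$ over $[0,U_2]$. Since $g_{\theta+(s,u)/X}=g_\theta n(s\xi_1+u\xi_2)$, the integral equals
\[
I=\int\E_{s,u}\,\phi\big(g_\theta n(s\xi_1+u\xi_2)\big)\,\alpha_1(\theta_1+s/X)\,\alpha_2(\theta_2+u/X)\,d\theta .
\]
Put
\[
\phi_{s,s'}(x)=\phi(xn(s\xi_1))\overline{\phi(xn(s'\xi_1))},\qquad
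\Psi(x)=\E_{s,s'}\big|\E_u\phi_{s,s'}(xn(u\xi_2))\big|^2 .
\]
By Cauchy--Schwarz in $u$ and then in $(s,s')$, the integrand of $I$ is bounded by
\[
\Psi(g_\theta)^{1/4}\big(\E_s|\alpha_1(\theta_1+s/X)|^2\big)^{1/2}\big(\E_u|\alpha_2(\theta_2+u/X)|^2\big)^{1/2}.
\]
The product of the last two factors has $L^2$ norm $1$ as a function of $\theta$. Therefore $|I|^4\le\int\Psi(g_\theta)\,d\theta$, and Lemma \ref{equi} gives
\[
|I|^4\le\int\Psi\,dm+O\big((PU_1U_2)^CX^{-\delta}\big).
\]
The element $n(t\xi_i)$ has norm $\gg P^{-C}(1+|t|)$ in each simple factor, and $\|\phi_{s,s'}\|_{C^r}\ll(PU_1)^C$. Apply Lemma \ref{mixing}, first with $n((u-u')\xi_2)$ and then with $n((s-s')\xi_1)$. We get
\[
\int\Psi\,dm=\E_{s,s'}\Big|\int\phi_{s,s'}\,dm\Big|^2+O\big((PU_1)^CU_2^{-\delta}\big)\ll P^CU_1^{-\delta}+(PU_1)^CU_2^{-\delta}.
\]
It remains to choose $U_2$ as a small power of $X$, and $U_1$ as a small power of $U_2$.
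\end{proof}

We apply this to $\phi=\Theta^\flat-\int\Theta^\flat dm$, with $\alpha_1=\hat A$ and $\alpha_2=\hat B$. The subtracted constant contributes nothing, because $\int\hat A=A(0)=0$. By \eqref{flat} and Cauchy--Schwarz, the integral of $X\Theta^\flat(g_\theta)\hat A\hat B$ over $\fM^2$ is $O(P^CTR^3)$. So, for an absolute constant $\delta_0>0$,
\begin{equation}\label{bulk}
E_{\rm bulk}\ll P^CTX^{1-\delta_0}.
\end{equation}

\section{Analysis of \texorpdfstring{$E_{\rm cusp}$}{the cusp}}\label{seccusp}

In this section we assume that $T$ exceeds a sufficiently large multiple of $P^C$. Write $z^{(1)},z^{(2)}$ for the two complex images of $z\in k_\infty$. For $\beta\in\R^2$ put
\[
\langle\beta\rangle=\big(1+|(\beta\cdot\xi)^{(1)}|\big)\big(1+|(\beta\cdot\xi)^{(2)}|\big).
\]
Whether $k_\infty$ is $\mathbb C$ or $\R^2$, we have
\begin{equation}\label{integrable}
\int_{\R^2}\langle\beta\rangle^{-2}(1+|\beta|)^{1/2}d\beta\ll P^C .
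\end{equation}
Let $Q(b)$ be a controlled positive integer multiple of $\Nm(b\cdot\xi)$ with integer coefficients. Its discriminant and its two outer coefficients are non-zero.

\begin{lemma}\label{approx}
If $\hgt(g_\theta)\ge T$, then there are $q\ge1$ and $b\in\Z^2$ with $q\mid Q(b)$ such that
\[
\hgt(g_\theta)\ll\frac{P^CX}{q\,\langle X(\theta-b/q)\rangle}.
\]
In particular $q\ll P^CX/T$.
\end{lemma}

\begin{proof}
Put $z=\theta\cdot\xi$. The lattice $\cO_k^2g_\theta$ consists of the vectors $(dX^{-1/2},(dz-a)X^{1/2})$ with $a,d\in\cO_k$, and it has covolume $\gg1$.

Suppose first that $k$ is a field, and let $\ell_1\le\dots\le\ell_4$ be the successive minima. Three vectors independent over $\Q$ span $k^2$ over $k$, and the lattice is stable under $\sqrt{d_k}$. So $\ell_4\ll P^C\ell_3$, and Minkowski's theorem gives $\ell_3\gg P^{-C}$. Hence
\[
\hgt(g_\theta)\ll\prod_i(1+\ell_i^{-1})\ll P^C(1+\ell_1^{-2}).
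\]
As $T$ is large, $\ell_1<1$. Thus a shortest vector has $d\ne0$.

If $k=\Q\times\Q$, the lattice is an orthogonal sum of two unimodular plane lattices. In each of these a shortest vector has non-zero first coordinate, and $\hgt(g_\theta)$ is bounded by a constant times the reciprocal of the product of their lengths.

In both cases we obtain $a,d\in\cO_k$ with $\Nm d\ne0$ and
\[
\hgt(g_\theta)\ll P^C\prod_{i=1,2}\Big(|d^{(i)}|X^{-1/2}\big(1+X|(z-a/d)^{(i)}|\big)\Big)^{-1}.
\]
Take a controlled integer $e_0\ge1$ with $e_0\cO_k\subset\Z\xi_1+\Z\xi_2$. Put $q=e_0|\Nm d|$, and define $b\in\Z^2$ by $b\cdot\xi=qa/d$. Then $\Nm(b\cdot\xi)=e_0^2\,\Nm a\,\Nm d$ is divisible by $q$.
\end{proof}

The congruence $y^2\equiv n\pmod q$ has $O(\tau(q)(n,q)^{1/2})$ solutions. Completing the square in $Q$ therefore gives
\begin{equation}\label{roots}
\#\{b_2\bmod q:q\mid Q(b_1,b_2)\}\ll P^C\tau(q)(b_1^2,q)^{1/2},
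\end{equation}
and likewise with the indices interchanged. If $(b_1,q)=g$ and $q=gq_1$, then $(b_1^2,q)=g(g,q_1)$. So for $J\ge1$,
\begin{equation}\label{gcd}
\sum_{q\le X}\frac{\#\{b\bmod q:q\mid Q(b),\ (b_1,q)\ge J\}}{q^2}\ll P^CX^\ve\sum_{\substack{g,q_1\le X\\g\ge J}}\frac{(g,q_1)^{1/2}}{g^{3/2}q_1}\ll P^CX^{\ve}J^{-1/2}.
\end{equation}

Take $J=\min(R,T)^{1/5}$. By Lemmas \ref{theta} and \ref{approx},
\[
(\Theta-\Theta^\flat)(g_\theta)\ll P^C\big(\mathcal K_1(\theta)+\mathcal K_2(\theta)+\mathcal K_3(\theta)\big).
\]
Here $\mathcal K_i(\theta)$ is the supremum of $Xq^{-1}\langle X(\theta-b/q)\rangle^{-1}$ over the pairs $(q,b)$ with $q\mid Q(b)$ and $q\ll P^CX/T$ that satisfy, respectively,
\begin{enumerate}
\item $(b_1,q)>J$ or $(b_2,q)>J$;
\item $|\theta-b/q|>J/X$;
\item neither (1) nor (2).
\end{enumerate}
These kernels have period $1$, and we bound their operator norms on $L^2(\T)$. By \eqref{integrable} and \eqref{gcd},
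\[
\int_{\T^2}(\mathcal K_1^2+\mathcal K_2^2)\ll P^CX^\ve J^{-1/2}.
\]
So the first two norms are $O(P^CX^\ve J^{-1/4})$.

For $\mathcal K_3$ we use Schur's test. Outside $\fM^2$ only moduli $q>R$ occur, since $J\le R$. Fix $\theta_1$ and consider $Y<q\le2Y$. There are $O(1+Y^2J/X)$ distinct rationals $b_1/q$ within $J/X$ of $\theta_1$. Each arises from at most $J$ pairs $(b_1,q)$. By \eqref{roots}, each pair admits $O(P^CX^\ve J)$ classes $b_2$. Each class contributes $O(J/Y)$ to the integral over $\theta_2$. The total is
\[
\ll P^CX^\ve J^4\Big(\frac1Y+\frac YX\Big)\ll P^CX^\ve J^4\Big(\frac1R+\frac1T\Big)\ll P^CX^\ve J^{-1}.
\]
The same bound holds with the variables interchanged. Summing over dyadic $Y$, we conclude that
\begin{equation}\label{cusp}
E_{\rm cusp}\ll P^CX^{1+\ve}\min(R,T)^{-1/20}.
\end{equation}

\section{Balancing the error terms and extracting the main term}\label{secbalance}

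Let $A_R\in\ell^2(\Z)$ have Fourier transform $\hat A1_{\fM}$, and define $B_R$ likewise. Then $\|A_R\|_2\le\|A\|_2$ and $E=\mathcal S(A,B)-\mathcal S(A_R,B_R)$.

\begin{proof}[Proof of Proposition \ref{minor}]
Take $T=X^{\delta_0/2}$. If $T$ is large enough in terms of $P$ for Section \ref{seccusp} to apply, combine \eqref{bulk} and \eqref{cusp}. Otherwise $X\ll P^C$, and Lemma \ref{count}(i) suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\mathcal N(A,B)$ denote the sum in the theorem. Apply Lemma \ref{param} to $\mathcal N(A,B)-\mathcal N(A_R,B_R)$. The terms with $|n|\le Y$ come from systems of height $O(Y^C)$. By Proposition \ref{minor} they contribute $O(Y^CX^{1+\ve}R^{-\delta}\|A\|_2\|B\|_2)$.

For $|n|>Y$ we use Lemma \ref{count}(i) at scale $X/|n|$. The coordinates that occur satisfy $n\mid e_1x_i$ for a fixed integer $e_1$. So these terms contribute
\[
\ll\frac{X^{1+\ve}}Y\sum_n\Big(\sum_{\substack{0<x\ll X\\n\mid e_1x}}|A(x)|^2\Big)^{1/2}\Big(\sum_{\substack{0<x\ll X\\n\mid e_1x}}|B(x)|^2\Big)^{1/2}\ll\frac{X^{1+\ve}}Y\|A\|_2\|B\|_2
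\]
to $\mathcal N(A,B)$, and the same bound holds for $\mathcal N(A_R,B_R)$. If $Y$ is a small power of $R$, both errors are acceptable. It remains to evaluate
\[
\mathcal N(A_R,B_R)=\int_{\fM^2}\Big(\sum_{F(\x)=0}w(\x/X)e(\theta_1x_1+\theta_2x_2)\Big)\hat A(\theta_1)\hat B(\theta_2)\,d\theta .
\]
Put $\theta=\kappa+\beta/X$ and apply Lemma \ref{param} to the inner sum. By Lemma \ref{count}(ii), the term with index $n$ equals
\[
(X/n)^2\sigma_n(\kappa,\beta)+O\big(R^3(X/|n|)^{3/2}\big).
\]
Here $\sigma_n\ll1$ is a finite sum of products of a Gauss sum and an oscillatory integral, and it does not depend on $X$. Hence the limit \eqref{sigma} exists and equals $\sum_n\sigma_n/n^2$, and the inner sum is $X^2\sigma(\kappa,\beta)+O(R^3X^{3/2})$. The last error contributes $O(R^6X^{1/2}\|A\|_2\|B\|_2)$, which is acceptable.
\end{proof}

\section{Further refinement on the major arcs}

For the sieve we need to insert divisibility conditions, with moduli up to a power of $X$, at only a logarithmic cost.

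\begin{proposition}\label{level}
There is an absolute constant $0<\delta_1\le1/100$ with the following property. Take a system of height $P$. Let $G_1,G_2$ be Hermitian forms of height at most $P$, integer valued on $\cC$, neither of which is a scalar multiple of $H$ or of $H'$. Let $|A|,|B|\le1$, and suppose that $\min(\cD(A),\cD(B))\le\eta X$ with $1/X\le\eta\le1$. Then for $1\le y\le X^{\delta_1}$,
\[
\sum_{d_1,d_2\le y}\mu^2(d_1)\mu^2(d_2)\Big|\sum_{\substack{v\in\cC\\d_1\mid G_1(v),\ d_2\mid G_2(v)}}W\Big(\frac v{\sqrt X}\Big)A(H(v))B(H'(v))\Big|\ll P^C(\log2y)^C\eta^\delta X^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $\cD(A)\le\eta X$, and that $A,B$ are supported on $n\ll P^CX$. Put $R=X^{1/100}$. Split the inner sum into cosets of $2d_1d_2\cL$, and apply Proposition \ref{minor} to each. On $\fM^2$ use Lemma \ref{count}(ii). The errors total $O((Py)^CX^{2-\delta})$, which is acceptable if $\delta_1$ is small.

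To bound the main terms, put
\begin{gather*}
\mathfrak I(\beta)=\int W(v)e\big(\beta_1H(v)+\beta_2H'(v)\big)dv,\\
\mathfrak g_{d_1,d_2}(\kappa)=\E_{v\in\cC}\,e\big(\kappa_1H(v)+\kappa_2H'(v)\big)1_{d_1\mid G_1(v)}1_{d_2\mid G_2(v)} .
\end{gather*}
Regard $\mathfrak g_{d_1,d_2}$ as a matrix indexed by the $\kappa_1,\kappa_2$ with exact denominators $q_1,q_2$. Let $\fm(q_1,q_2)$ be the sum of its operator norms over squarefree $d_1,d_2\le y$. Lemma \ref{gauss} in the appendix shows that
\begin{equation}\label{gausssum}
\sum_{q_1,q_2\ge1}q_1^{c}\,\fm(q_1,q_2)^2\ll P^C(\log2y)^C
\end{equation}
for some absolute $0<c\le\frac12$. Differencing as in Lemma \ref{theta}, with integrals in place of sums, gives
\[
\mathfrak I(\beta)\ll P^C\int_{k_\infty}\big(1+|u|+|(\beta\cdot\xi)u|\big)^{-5}du\ll P^C\langle\beta\rangle^{-1}.
\]

Let $\mathsf a(q,t)^2$ be the sum of $|\hat A(\kappa+t/X)|^2$ over the $\kappa$ with exact denominator $q$. Define $\mathsf b$ likewise from $B$. The main terms total
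\[
\ll P^C\sum_{q_1,q_2\le R}\int_{[-R,R]^2}\fm(q_1,q_2)\,|\mathfrak I(\beta)|\,\mathsf a(q_1,\beta_1)\,\mathsf b(q_2,\beta_2)\,d\beta .
\]
The arcs are disjoint, so Parseval's identity gives $\sum_{q\le R}\int_{-R}^R(\mathsf a^2+\mathsf b^2)\,dt\ll P^CX^2$. By Cauchy--Schwarz, \eqref{integrable} and \eqref{gausssum}, the main terms are therefore
\[
\ll P^C(\log2y)^CX\Big(\sum_{q\le R}\int_{-R}^R\frac{\mathsf a(q,t)^2}{(q(1+|t|))^c}\,dt\Big)^{1/2}.
\]
Inside the bracket, the range $q(1+|t|)>U$ contributes $O(P^CU^{-c}X^2)$. In the remaining range, partial summation gives $\hat A(\kappa+t/X)\ll P^CU\eta X$, so that range contributes $O(P^CU^5\eta^2X^2)$. Take $U=\eta^{-1/5}$.
\end{proof}

\section{Attaching a third weight}\label{sectorus}

From now on $k$ and $L$ are the fixed algebras attached in Section \ref{algebra} to the pair $(H_2,H_3)$. We identify $K^2$ with $L$ by a fixed generator. Let $\mathbf T$ be the torus over $\Q$ defined in $L$ by $\gamma\bar\gamma=1$. By \eqref{trace},
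\begin{equation}\label{invariance}
H_2(\gamma v)=H_2(v),\qquad H_3(\gamma v)=H_3(v)\qquad(\gamma\in\mathbf T).
\end{equation}
Fix a smooth compactly supported function $W$. Fix a lattice coset $\cC$ on which all four $H_i$ are integer valued, and write $\cC_p$ for its $p$-adic closure. Implied constants may depend on these choices.

Let $S$ be a finite set of primes containing all primes below a large absolute constant. We choose it so that every $p\notin S$ is unramified in $L$ and has $\cC_p=\cO_L\otimes\Z_p$, with the $H_i$ non-singular and pairwise non-proportional modulo $p$. Ideals of $\cO_L$ below have finite norm prime to $S$. For such an ideal $\fD$ put
\[
\cC(\fD)=\{v\in\cC:v\in\fD\otimes\Z_p\text{ for all }p\notin S\}.
\]
This is a lattice coset of index $\Nm\fD$ in $\cC$.

\subsection{Cells of ideals} If $p\,\|\,\Nm\fD$, then the prime factor $\fP$ of $\fD$ above $p$ has degree one. So $p$ splits in $K$, and $\fP,\bar\fP$ lie over different primes of $K$. Let $j(\fD)$ be the number of such $p$. Conjugating any subset of these prime factors produces $2^{j(\fD)}$ ideals of the same norm. We call them the \emph{variants} of $\fD$.

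\begin{lemma}\label{cells}
The variants of $\fD$ can be partitioned into \emph{cells} $\{\gamma\fD_0:\gamma\in\cG\}$. Here $1\in\cG\subset\mathbf T(\Q)$, the ideals $\gamma\fD_0$ are distinct, $\gamma\cC(\fD_0)=\cC(\gamma\fD_0)$, and each $\gamma$ lies in a fixed compact subset of $\mathbf T(\R)$. The number of cells is $O(1)$ if $k\not\cong K$, and $O(\log2\Nm\fD)$ if $k\cong K$.
\end{lemma}

\begin{proof}
For a variant $\fD'$, the ideal $\fD'\fD^{-1}$ has the form $\mathfrak c/\bar{\mathfrak c}$. So it is the ideal of an element $t_{\fD'}\in\mathbf T(\mathbb A)$ that is trivial at $S$ and at infinity.

Let $U=U_\infty\times\prod_pU_p$. Here $U_\infty$ is a relatively compact open neighbourhood of $1$, and $U_p$ is the open subgroup of units in $\mathbf T(\Q_p)$ that preserve $\cC_p$.

If $k\not\cong K$, then $\mathbf T$ is anisotropic, so $\mathbf T(\mathbb A)/\mathbf T(\Q)$ is compact. It is covered by $O(1)$ translates of $U$. If $k\cong K$, the quotient is the idele class group of $k$, which is the product of a compact group and $\R$. The real coordinate of $t_{\fD'}$ is $O(\log\Nm\fD)$, so $O(\log2\Nm\fD)$ translates suffice.

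Assign each variant to one translate containing it. For two variants $\fD_0,\fD'$ assigned to the same translate, $t_{\fD'}t_{\fD_0}^{-1}\in\gamma UU^{-1}$ for some $\gamma\in\mathbf T(\Q)$. This $\gamma$ has the stated properties.
\end{proof}

Since $\gamma\,\Nm\fD\in\cO_L$, every $\gamma\in\cG$ has height $O(\Nm\fD)$.

\begin{lemma}\label{generic}
For each $\gamma\in\cG$, all but at most eight $\gamma'\in\cG$ have the following property. The pair $(H_1\circ\gamma,H_1\circ\gamma')$ is regular, and neither $H_4\circ\gamma$ nor $H_4\circ\gamma'$ is proportional to a member of it.
\end{lemma}

\begin{proof}
The map $h\mapsto\gamma^*h\gamma$ multiplies $\det$ by a constant and fixes $h_2,h_3$. So it is an isometry of $(\mathrm{Herm},\det)$. As $\mathbf T$ is connected, it acts on the non-degenerate plane $\{h_2,h_3\}^\perp$ by a rotation $t(\gamma)$. This rotation is trivial only if $\gamma$ is a scalar in $K$.

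For distinct $\gamma,\gamma'\in\cG$, the ideal of $\gamma'/\gamma$ has $p$-part $\bar\fP/\fP$ for some $p$. Its valuations at the two primes of $L$ above $\fP\cap\cO_K$ differ, so $\gamma'/\gamma\notin K$. Thus the rotations $t=t(\gamma'/\gamma)$ are distinct as $\gamma'$ varies.

Let $u_1,u_4$ be the projections of $h_1,h_4$ to the plane. They are non-isotropic by \eqref{nondeg}. The pair fails to be regular only if the inner product of $h_1$ and $th_1$ equals $\pm\det h_1$. This inner product is
\[
\det(h_1-u_1)+\tfrac12\operatorname{tr}(t)\det u_1 .
\]
So failure leaves two values of $\operatorname{tr}t$, and hence at most four rotations.

Proportionality means that $t^{\pm1}h_4=\lambda h_1$, where $\lambda^2=\det h_4/\det h_1$. A rotation is determined by the image of $u_4$, so this excludes at most four more.
\end{proof}

\subsection{Amplification} The next estimate is the counterpart for our surfaces of \cite[Proposition 1.2]{GP}.

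\begin{proposition}\label{amplify}
Let $\{\gamma\fD_0:\gamma\in\cG\}$ be a cell of ideals of norm $D$. Let $\cE\subset\cC(\fD_0)$ be a union of residue classes modulo $q$. Let
\[
\nu(n)=1_{(n,q_0)=1}\sum_{d\mid n}\lambda_d,
\]
where $|\lambda_d|\le1$ is supported on squarefree $d\le y\le X^{\delta_1}$. Let $|A_i|\le1$ and $\cD(A_1)\le\eta X$, with $1/X\le\eta\le1$. Then
\[
\E_{\gamma\in\cG}\sum_{v\in\gamma\cE}W\Big(\frac v{\sqrt X}\Big)\nu(H_4(v))\prod_{i=1}^3A_i(H_i(v))\ll\frac{\mathcal M}{|\cG|^{1/2}}+(qq_0D\log2y)^C\eta^\delta X^2,
\]
where, for a suitable constant $c_0$,
\[
\mathcal M=\max_{\gamma\in\cG}\sum_{v\in\gamma\cE,\ |v|\le c_0\sqrt X}\big(1+|\nu(H_4(v))|^2\big).
\]
\end{proposition}

\begin{proof}
Put $f(v)=W(v/\sqrt X)A_1(H_1(v))\nu(H_4(v))$. By \eqref{invariance}, the left side equals
\[
\sum_{v\in\cE}A_2(H_2(v))A_3(H_3(v))\,\E_\gamma f(\gamma v).
\]
Only points with $|v|\le c_0\sqrt X$ contribute. By Cauchy--Schwarz, the square of its absolute value is
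\[
\ll\min(\mathcal M,X^2)\ \E_{\gamma,\gamma'}\sum_{v\in\cE}f(\gamma v)\overline{f(\gamma'v)} .
\]
The pairs excluded in Lemma \ref{generic} contribute $O(\mathcal M/|\cG|)$ to the average.

For any other pair, split $\cE$ into classes modulo $2qq_0$ and open both divisor sums. Proposition \ref{level} then applies to the forms $(H_1\circ\gamma,H_1\circ\gamma')$, with $G_1=H_4\circ\gamma$, $G_2=H_4\circ\gamma'$ and $P\ll(qq_0D)^C$.
\end{proof}

The following use of typical factorisations is modelled on the argument of Daboussi and K\'atai \cite{Ka}.

\begin{proof}[Proof of Theorem \ref{three}]
By symmetry assume that $\cD(A_1)\le\eta X$. In Lemma \ref{param}, the terms with $|n|>Y$ contribute $O(X^2/Y)$. Each other term is a finite sum of expressions
\[
\sum_{v\in\cC}W(v/\sqrt X)\prod_{i\le3}A_i(H_i(v)),
\]
with $\iota$ replaced by $n\iota/\Nm\fa$. It suffices to treat one such expression.

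Let $z$ be large. Let $\fD(v)$ be the part of $v\cO_L$ above the primes $p\le z$ outside $S$, and regard $v$ as a random element of $\prod_p\cC_p$. The events $p\,\|\,\Nm\fD(v)$ are independent. They have probability $r_p/p+O(p^{-2})$, where $r_p$ is the number of primes of degree one above $p$. We have $\sum_{p\le z}r_p/p\sim\rho\log\log z$, where $\rho$ is the number of field factors of $L$. Note that $\rho=2$ if $k\cong K$. Also $\E\log\Nm\fD(v)\ll\log z$.

By the inequalities of Chebyshev and Markov, with probability $1-o(1)$ as $z\to\infty$ we have
\[
j(\fD(v))\ge0.9\rho\log\log z,\qquad\log\Nm\fD(v)\le(\log z)^{1.1}.
\]
Such an ideal has at least $(\log z)^{0.62\rho}$ variants, and they are equally likely. By Lemma \ref{cells}, with probability $1-o(1)$ it also lies in a cell of size at least $(\log z)^{0.1}$.

These conditions single out finitely many cells, and they define a periodic subset of $\cC$. For $X$ large in terms of $z$, its complement contributes $o_{z\to\infty}(X^2)$.

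To each of these cells apply Proposition \ref{amplify}, with $\nu=1$ and $\cE=\{v\in\cC:\fD(v)=\fD_0\}$. Then $\gamma\cE=\{v\in\cC:\fD(v)=\gamma\fD_0\}$, and for large $X$ the quantity $\mathcal M$ is $O(X^2)$ times the density of $\cE$. Summing over the cells gives
\[
O\big((\log z)^{-1/20}X^2\big)+O_z(\eta^\delta X^2).
\]
Choose $z$ large, and then $\eta$ small.
\end{proof}

\section{Prime solutions}

In this section we prove Theorem \ref{primes}.

\subsection{Choosing the coset} At each place $p\le\infty$, the given local solution has the form $r_p\x(u_p)$ with $r_p\in\Q_p^\times$. For all large $p$ we may replace it by one with $r_p=1$.

Some finite prime ramifies in $K$, and at that prime some unit is not a local norm. Multiplying the local solution there by this unit preserves the hypothesis. We may therefore arrange that the product of the Hilbert symbols $(r_p,\Delta)_p$ is $1$. Then there is $r_0\in\Q^\times$ such that every $r_p/r_0$ is a local norm from $K$. After replacing $\iota$ by $r_0\iota$ and rescaling the $u_p$, every local solution has the form $\x(u_p)$.

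Take $S$ large. For $p\notin S$ put $\cC_p=\cO_L\otimes\Z_p$. For $p\in S$, let $\cC_p$ be a small ball near $u_p$ on which $H_1,H_2,H_3$ are units and $H_4$ is a non-zero $p$-adic integer of constant valuation. These conditions define a coset $\cC$ as in Section \ref{sectorus}. Rescaling and perturbing $u_\infty$, we find a non-zero $W\ge0$ on whose support $0<H_i<1$ for all $i$ and $\Nm_{L/\Q}\ne0$.

\subsection{A model for the primes} Put $Z=\exp(\sqrt{\log X})$, $\Pi=\prod_{p<Z}p$ and $V=\prod_{p<Z}(1-1/p)$. On $1\le n\le X$ define
\[
\Lambda'(n)=1_{n\text{ prime}}\log n,\qquad\Lambda^\sharp(n)=V^{-1}1_{(n,\Pi)=1}\big(1-\psi(n)n^{\beta_*-1}\big).
\]
Both functions are $O(\log X)$. The second is the corrected Cram\'er model of \cite{TT}, with $\psi$ and $\beta_*$ chosen as follows.

\begin{lemma}\label{model}
One can take either $\psi=0$ and $q_*=1$, or a real primitive character $\psi$ of conductor $q_*\le\exp((\log X)^{2/5})$ and a number $0<\beta_*<1$, so that for every fixed $b>0$,
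\[
\cD(\Lambda'-\Lambda^\sharp)\ll_bXq_*^{-b}\exp\big(-\tfrac12(\log X)^{2/5}\big).
\]
In the second case $q_*\to\infty$ with $X$.
\end{lemma}

\begin{proof}
Progressions with difference at least $Z$, and non-reduced classes, contribute $O(X\log X/Z)$. By Page's theorem \cite[Chapters 14 and 20]{Da}, at most one real primitive character $\psi$ of conductor $q_*<Z$ has a zero $\beta_*>1-c/\sqrt{\log X}$. Moreover, for $q<Z$, $(a,q)=1$ and $x\le X$,
\[
\sum_{\substack{n\le x\\n\equiv a\,(q)}}\Lambda'(n)=\frac1{\phi(q)}\Big(x-1_{q_*\mid q}\,\psi(a)\frac{x^{\beta_*}}{\beta_*}\Big)+O\big(Xe^{-c\sqrt{\log X}}\big).
\]
The same formula holds for $\Lambda^\sharp$. To see this, apply Lemma \ref{fl} in each reduced class modulo $[q,q_*]$, sum by parts, and use the primitivity of $\psi$.

If there is no such character, or if $q_*>\exp((\log X)^{2/5})$, we take $\psi=0$ instead. In the latter case this costs $O(X/\phi(q_*))$. The last assertion holds because $L(1,\psi)\ne0$.
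\end{proof}

If $\psi\ne0$, let $p_*$ be the largest prime factor of $q_*$. For large $X$ we have $p_*\notin S$ and $p_*\,\|\,q_*$, and $p_*\to\infty$.

Let $j=\lceil B_0\log\log X\rceil$, where $B_0$ is a large absolute constant chosen below. Let $D$ be a product of $j$ distinct primes from the set
\[
\mathcal P=\{p\le\exp((\log X)^{1/4}):\ p\notin S,\ p\ne p_*,\ p\text{ splits in }K\text{ and in }k\}.
\]
Then $D\le\exp((\log X)^{1/3})$, and $\cO_L$ has ideals of norm $D$. Let $q_0$ be the product of the primes outside $S$ that divide $q_*D$.

Put $y=X^{\delta_1}$ and $z=y^{1/s}$, where $s$ is a large absolute constant. Let $\lambda_d^-$ be the lower bound weights of Lemma \ref{fl} for the primes $p<z$ with $p\notin S$ and $p\nmid q_0$. Define $\nu(n)=1_{(n,q_0)=1}\sum_{d\mid n}\lambda_d^-$. For an ideal $\fD$ of norm $D$, put
\[
\Sigma_\fD(f_1,f_2,f_3)=\sum_{v\in\cC(\fD)}W(v/\sqrt X)\,\nu(H_4(v))\prod_{i=1}^3f_i(H_i(v)).
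\]
Until $B_0$ is chosen, the exponents $C$ do not depend on it.

\subsection{The main term}

\begin{lemma}\label{mainterm}
We have $\Sigma_\fD(\Lambda^\sharp,\Lambda^\sharp,\Lambda^\sharp)\gg X^2D^{-1}(\log X)^{-C}$.
\end{lemma}

\begin{proof}
Split $\cC(\fD)$ into cosets $\cC'$ of $\cL'$, where $\cL'$ is $2q_*D$ times the underlying lattice. Only the cosets on which $H_1H_2H_3H_4$ is prime to $q_0$ contribute. On such a coset $\epsilon_i=\psi(H_i)$ is constant. The weight
\[
W'=W\prod_{i\le3}\big(1-\epsilon_i(XH_i)^{\beta_*-1}\big)
\]
is non-negative and has bounded derivatives.

Let $p\notin S$ and $p\nmid q_0$. Each condition $p\mid H_i$ has density $1/p+O(p^{-2})$, and any two hold together with density $O(p^{-2})$. Let $\mathcal U$ be the product, over these primes $p<Z$, of the density of $p\nmid H_1H_2H_3$. Let $g(p)$ be the density of $p\mid H_4$, taken conditionally on $p\nmid H_1H_2H_3$ when $p<Z$. Then $\mathcal U\gg(\log X)^{-C}$ and $g(p)\ll1/p$.

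Fix $d$ in the support of $\lambda^-$, and sift the points $v\in\cC'$ with $d\mid H_4(v)$. Lemma \ref{fl} with level $y$, together with Lemma \ref{count}(ii), gives
\[
\sum_{\substack{v\in\cC',\ d\mid H_4(v)\\(H_1H_2H_3(v),\Pi)=1}}W'\Big(\frac v{\sqrt X}\Big)=\big(1+O(e^{-c\sqrt{\log X}})\big)\frac{X^2\,\mathcal U g(d)}{\operatorname{covol}\cL'}\int W'+O(X^{7/4}).
\]
For large $s$ we have $\sum_d\lambda_d^-g(d)\gg(\log X)^{-C}$, while $\sum_d|\lambda_d^-|g(d)\ll(\log X)^C$. So, up to an error $O(X^{9/5})$, every coset contributes a non-negative amount. This amount is $\gg X^2(\operatorname{covol}\cL')^{-1}(\log X)^{-C}$ if all $\epsilon_i\le0$.

It remains to show that a proportion $\gg(\log X)^{-C}$ of the cosets have $(H_1H_2H_3H_4,q_0)=1$ and all $\epsilon_i\le0$. A non-singular quaternary form modulo $p$ does not vanish on a hyperplane. So for $p\mid q_0$, each $H_i$ is a non-zero quadratic polynomial modulo $p$ on $\cC(\fD)$. The coprimality condition therefore has density at least $\prod_{p\mid q_0}(1-8/p)$.

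If $\psi\ne0$, we adjust the signs at $p_*$, as in \cite[Lemma 4.3]{Sun}. The forms $H_1,H_2,H_3$ are irreducible and pairwise non-proportional modulo $p_*$. By Weil's bound, each pattern of their Legendre symbols has density $\frac18+o(1)$. Whatever the residues at the other primes, one pattern makes all $\epsilon_i=-1$.
\end{proof}

\subsection{The error terms} Call a quantity \emph{negligible} if it is $O(X^2D^{-1}\exp(-(\log X)^{1/3}))$. By Lemma \ref{model}, the function $(\Lambda'-\Lambda^\sharp)/\log X$ admits a value of $\eta$ for which $(q_*D\log X)^C\eta^\delta X^2$ is negligible.

\begin{lemma}\label{errors}
Both $\Sigma_\fD(\Lambda^\sharp,\Lambda'-\Lambda^\sharp,\Lambda')$ and $\Sigma_\fD(\Lambda^\sharp,\Lambda^\sharp,\Lambda'-\Lambda^\sharp)$ are negligible.
\end{lemma}

\begin{proof}
Let $\nu^+$ be the upper bound sieve of level $y$ for $\Pi$, and put $f(n)=\nu^+(n)-1_{(n,\Pi)=1}$. Then $0\le f\le\tau$ and $\sum_{n\le X}f(n)\ll Xe^{-c\sqrt{\log X}}$. Let $v\in\cC$ run over the support of $W(v/\sqrt X)$. By Cauchy--Schwarz and Lemma \ref{count}(i),
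\[
\sum_vf(H_1)\tau(H_4)\le\Big(\sum_vf(H_1)\Big)^{1/2}\Big(\sum_v\big(\tau(H_1)^3+\tau(H_4)^3\big)\Big)^{1/2}\ll X^2e^{-c\sqrt{\log X}}.
\]
So we may replace $1_{(H_1,\Pi)=1}$ by $\nu^+(H_1)$ at negligible cost.

Now split into the cosets $\cC'$ of the previous proof, and absorb $1-\epsilon_1H_1^{\beta_*-1}$ into the smooth weight. Apply Proposition \ref{level} to $(H_2,H_3)$, with $G_1=H_1$, $G_2=H_4$ and $P\ll(q_*D)^C$.
\end{proof}

By Lemma \ref{cells}, there is a cell of ideals of norm $D$ with $|\cG|\gg2^j/\log X$. Apply Proposition \ref{amplify} to it, with $\cE=\cC(\fD_0)$. Opening the square of $\nu$ gives
\[
\mathcal M\ll\frac{X^2}D\sum_{d_1,d_2\le y}\frac{\tau([d_1,d_2])}{[d_1,d_2]}\ll\frac{X^2}D(\log X)^C .
\]
So the average of $\Sigma_\fD(\Lambda'-\Lambda^\sharp,\Lambda',\Lambda')$ over the cell is $O(2^{-j/2}X^2D^{-1}(\log X)^C)$, up to a negligible term.

We now fix $B_0$ so large that this is of smaller order than the bound in Lemma \ref{mainterm}. Together with Lemma \ref{errors}, this shows that some ideal $\fD$ of norm $D$ satisfies
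\begin{equation}\label{eachD}
\Sigma_\fD(\Lambda',\Lambda',\Lambda')\gg X^2D^{-1}(\log X)^{-C}.
\end{equation}

\subsection{Completion of the proof} We sum over $D$, as in \cite[Section 4]{GP}. Let $\mathcal V$ be the set of $v\in\cC$ in the support of $W(v/\sqrt X)$ such that $H_1(v),H_2(v),H_3(v)$ are prime and $H_4(v)$ has no prime factor $p<z$ outside $S$. For $v\in\mathcal V$, the integer $H_4(v)$ has at most $s/\delta_1$ prime factors outside $S$, and a fixed number in $S$.

Choose a fixed integer $e_2$ with $e_2\cC\subset\cO_L$, and put $N(v)=|\Nm_{L/\Q}(e_2v)|$. By \eqref{eachD},
\[
\#\{v\in\mathcal V:D\mid N(v)\}\gg X^2D^{-1}(\log X)^{-C}.
\]
We have $\sum_{p\in\mathcal P}1/p\ge\frac1{20}\log\log X$, even after deleting any $j$ primes from $\mathcal P$. Hence
\[
\sum_D\frac1D\ge\frac1{j!}\Big(\frac{\log\log X}{20}\Big)^j\ge(\log X)^{-C},
\qquad\text{and so}\qquad
\sum_{v\in\mathcal V}\tau(N(v))\gg\frac{X^2}{(\log X)^C}.
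\]
All conjugates of an element $v\in\mathcal V$ have size $\asymp\sqrt X$. So each ideal of $\cO_L$ is generated by $e_2v$ for $O(1)$ such $v$. Therefore
\[
\sum_{v\in\mathcal V}\tau(N(v))^2\ll\sum_{n\ll X^2}\tau_4(n)\tau(n)^2\ll X^2(\log X)^C .
\]
Cauchy--Schwarz now gives $|\mathcal V|\gg X^2(\log X)^{-C}$.

The map $v\mapsto\x(v)$ has bounded fibres on $\mathcal V$. Indeed, $\x(v')=\x(v)$ forces $v'=\epsilon v$, where $\epsilon\in K$ has bounded conjugates. The ideal of $K$ generated by the two coordinates of $v'$ has bounded denominator, and its norm divides a fixed multiple of the prime $H_1(v)$. This leaves $O(1)$ choices for the ideal $(\epsilon)$, and so $O(1)$ choices for $\epsilon$. The lower bound in Theorem \ref{primes} follows.

Finally, a polynomial that does not vanish identically on the cone pulls back to a non-zero polynomial in $v$. This has $O(X^{3/2})$ zeros in $\mathcal V$, which proves Zariski density.\qed

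\appendix

\section{Gauss sums on the major arcs}

\begin{lemma}\label{gauss}
In the setting of Proposition \ref{level}, the estimate \eqref{gausssum} holds.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the matrix $\mathfrak g_{d_1,d_2}$ is a tensor product of local matrices. For $\mathbf e\in\{0,1\}^2$, let $\fm_p^{\mathbf e}(i,j)$ be the operator norm of the matrix with entries
\[
\E_{v\in\cC_p}\,e\big(\kappa_1H(v)+\kappa_2H'(v)\big)1_{p^{e_1}\mid G_1(v)}1_{p^{e_2}\mid G_2(v)},
\]
where $\kappa_1,\kappa_2$ have exact denominators $p^i,p^j$. Put $l=\max(i,j)$, and let $Q$ be as in Section \ref{seccusp}.

Choose a controlled positive integer $E$ divisible by $2\Delta$ and by the following:
\begin{itemize}
\item all denominators in the data, and the numerator of $\operatorname{covol}\cL$;
\item the discriminant and the outer coefficients of $Q$, and the numerators of $\det h$ and $\det h'$;
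\item the numerators of non-zero minors expressing the linear independence of $h,h'$, and of each $G_i$ from $H$ and from $H'$.
\end{itemize}
Write $E_p$ for the $p$-part of $E$. We claim that
\begin{align}
\fm_p^{\mathbf e}(i,j)&\ll(p^{e_1+e_2}E_p)^C(l+1)p^{-l},\label{loc1}\\
\fm_p^{\mathbf e}(i,j)&\ll p^{-1}\qquad(p\nmid E,\ \mathbf e\ne0).\label{loc2}
\end{align}

For \eqref{loc1} we may assume $l\ge1$. Write $\kappa=b/p^l$ with $p\nmid(b_1,b_2)$. Split $\cC_p$ into cosets of $p^s(\cO_K\otimes\Z_p)^2$ on which the indicator functions are constant, with $p^s\le(p^{e_1+e_2}E_p)^C$. Put $h_b=b_1h+b_2h'$. By differencing, the squared average over one coset is at most $(p^sE_p)^C$ times the probability that $h_bu\equiv0\pmod{p^l}$, for random $u\in(\cO_K\otimes\Z_p)^2$.

The matrices $h,h'$ are linearly independent over $K$, since $\mathrm{Herm}\otimes K=M_2(K)$. So at each prime above $p$, the elementary divisors of $h_b$ are $1$ and $Q(b)$, up to bounded powers of $E$. Hence each entry of our matrix is
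\[
\ll(p^{e_1+e_2}E_p)^Cp^{-2l}\,(p^l,Q(b)).
\]
If $p^t\mid Q(b)$, then $(b_1,p^t)$ divides $Q(0,1)$, because $b$ is primitive. As in \eqref{roots}, a given $b_1$ therefore admits $O(E_p^C)$ such classes $b_2$ modulo $p^t$. So $\sum_{b_2}(p^l,Q(b))\ll E_p^C(l+1)p^l$. The same holds with the indices interchanged, and Schur's test gives \eqref{loc1}.

For \eqref{loc2}, suppose that $e_1=1$. The matrix is a compression of the bilinear form
\[
(f,f')\mapsto\E_v\,f(H(v))f'(H'(v))1_{p\mid G_1(v)}1_{p^{e_2}\mid G_2(v)}
\]
on $L^2(\Z_p)$. By Cauchy--Schwarz, it suffices to show that the image of the measure $1_{p\mid G_1(v)}dv$ under $H$, and likewise under $H'$, has density $O(1/p)$.

The form $H$ is a submersion modulo $p$ away from $v\equiv0$. So the part $v\not\equiv0$ has density at $n$ equal to
\[
p^{-3}\,\#\{0\ne v\in\mathbb F_p^4:H(v)=n,\ G_1(v)=0\}.
\]
This is $O(1/p)$, because $H-n$ is irreducible modulo $p$ and does not divide $G_1$. By homogeneity, the vectors divisible by exactly $p^a$ contribute $O(p^{-2a})$. This proves \eqref{loc2}.

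Let $\fm_p=\sum_{\mathbf e}\fm_p^{\mathbf e}$, where only $\mathbf e=0$ is included if $p>y$. Suppose that $p\nmid E$. Then $\fm_p(0,0)\le1+O(1_{p\le y}/p)$. For $l\ge1$ we have $\fm_p(i,j)\ll p^{-2/3-cl}$ for a small absolute $c>0$. This follows from \eqref{loc1} when $\mathbf e=0$, and from a weighted geometric mean of \eqref{loc1} and \eqref{loc2} otherwise. Hence
\[
\sum_{i,j\ge0}p^{ci}\fm_p(i,j)^2\le1+O(1_{p\le y}/p)+O(p^{-4/3}).
\]
For $p\mid E$ the same sum is at most $E_p^C$, by \eqref{loc1}. The left side of \eqref{gausssum} is bounded by the product of these sums over all $p$, and the lemma follows.
\end{proof}

\end{document}
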